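# CANONICAL BASES AND TILTING BUNDLES ON QUIVER VARIETIES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct canonical bases in the equivariant $K$-theory of quiver varieties for every quiver, and we prove that they are positive. They come from the summands of a tilting bundle whose endomorphism algebra is Koszul. For Dynkin quivers they are the bases of Varagnolo and Vasserot.

## Contents

1. Introduction
2. Reminder on quiver varieties
3. Weights on the nilpotent cone
4. Clifford modules
5. The involution and the metric
6. Construction of the signed basis
7. The Dynkin case
8. Example

## 1. Introduction

Lusztig conjectured in [20] that the equivariant $K$-theory of a Dynkin quiver variety has a signed basis, singled out by an involution and a metric. Varagnolo and Vasserot [25] proved this for a maximal torus of the framing group, and Nakajima [21] treated the whole group. These proofs use extremal weight modules of quantum affine algebras. They do not apply to other quivers, and they do not give the positivity expected in [25, §1].

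The model for positivity is the theorem of Bezrukavnikov and Mirković [7] on Slodowy varieties: the basis consists of the summands of a tilting bundle with a Koszul endomorphism algebra. Parabolic versions, which cover type $A$, are studied in [11], [23]. Hikita [15] conjectured such a statement for symplectic resolutions having a Hamiltonian torus with finitely many fixed points, and proved it in the hypertoric case. Tilting bundles exist in general by Kaledin [18], so the difficulty is the positivity of their grading. The positivity theorem of Fang and He [12] concerns multiplication in the modified quantum group, rather than sheaves or the metric.

We prove the full statement for all quiver varieties. Loops and multiple arrows are allowed, and nothing is assumed about fixed points. To each generic slope we attach an involution and a metric. Theorem A says that the signed bases exist, that they come from a tilting bundle with a Koszul endomorphism algebra, and that the metric is positive on them. Theorem B says that for a Dynkin quiver one slope gives the bases of [25]. These are therefore positive in all types $ADE$.

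The involution is defined with the windows of Špenko–Van den Bergh [24] and Halpern-Leistner–Sam [14]. The basis comes from simple perverse coherent modules over a Clifford algebra on the nilpotent cone. This $t$-structure is closely related to the Koszul-perverse $t$-structure of Cautis–Williams, applied to quivers by Cautis [10], who also announces a bar duality. The main new point is that its heart is mixed. We deduce this from a purity statement for several commuting monodromies, an analogue of the theorem of Cattani–Kaplan–Schmid [9] and Kashiwara–Kawai [19].

We do not treat general symplectic resolutions, and we do not compare our involution with the one defined in [15] through stable envelopes.

## 2. Reminder on quiver varieties

**2.1.** Let $(I,\Omega)$ be a finite quiver. Fix $I$-graded spaces $V,W$ of dimensions $\alpha=(a_i)$, $\lambda=(\ell_i)$. Put
$$G=\prod_i GL(V_i),\qquad N=\bigoplus_{h\in\Omega}\operatorname{Hom}(V_{h''},V_{h'})\oplus\bigoplus_i\operatorname{Hom}(W_i,V_i),\qquad M=N\oplus N^*.$$
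Let $\mu:M\to\mathfrak g^*$ be the moment map, and $j:Z\to M$ its derived zero fibre. Fix a character $\zeta\in\mathbb Z^I$ of $G$ with $\zeta\cdot\gamma\ne0$ for $0<\gamma\le\alpha$. We assume that the quiver variety $Q=Z^{ss}/G$ is not empty. It is smooth and symplectic of dimension $d=2\dim N-2\dim G$, and projective over an affine cone. Let $\kappa:F\to Q$ be the fibre over the vertex.

Let $H$ be the product of $G_\lambda=\prod GL(W_i)$, or of its diagonal torus $T_\lambda$, with the torus $(\mathbb C^\times)^\Omega$ rescaling the arrows. If the quiver is a forest, the last factor may be omitted. In all cases some central cocharacter $\sigma$ of $G\times H$ acts on $N$ with weight one.

Let $\mathbb C^\times$ scale $M$ with weight one, and let $q$ be its tautological character. The canonical bundle of $Q$ is $q^{-d}$. Set
$$\tilde H=H\times\mathbb C^\times,\qquad \mathbb G=G\times\tilde H,\qquad \mathbf W=K^{\tilde H}(F),\qquad\mathbf W'=K^{\tilde H}(Q).$$
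Let $\mathbf R$ be the representation ring of $\tilde H$, and $\mathbf X$ the set of simple $H$-modules. On representation rings, the bar inverts $q$ and fixes the modules of $G\times H$. The map $\dagger$ fixes $q$ and dualizes these modules. The map $*$ is their composite.

**Convention.** Functors are derived. We write $D(\cdot)$ for the bounded derived category of equivariant coherent sheaves or modules. Ext groups on $Q$ and $Z/G$ are regarded as $\tilde H$-modules. The simple $G$-module of highest weight $\chi$ is $V_\chi$.

**2.2.** Regard $s\in\mathbb R^I$ as a real character of $G$, and put
$$\nabla=s+\sum_\varpi\left[-\tfrac12,\tfrac12\right]\varpi,$$
where $\varpi$ runs over the weights of $N$ with multiplicities. These weights span, since $Q\neq\emptyset$. Each facet of $\nabla$ is a level set of a sum of some of the coordinates. We call $s$ a *slope* if the boundary of $\nabla$ contains no weight. Fix a slope.

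Let $\mathcal W\subset D(Z)$ consist of the complexes $\mathcal F$ such that all weights of the derived fibre of $j_*\mathcal F$ at $0$ lie in $\nabla$.

Put $Y=M\times\mathfrak g$ and $\varphi(m,\xi)=\langle\mu(m),\xi\rangle$. Linear forms on $\mathfrak g$ are given cohomological degree $2$ and character $q^2$. Let $\operatorname{MF}(Y)$ be the category of equivariant graded matrix factorizations of $\varphi$. We use the following results.

(a) There is an equivalence $D(Z)\simeq\operatorname{MF}(Y)$ under which $j_*$ is restriction to $M\times0$. It induces $D(Q)\simeq\operatorname{MF}(Y^{ss})$. See [16] and [14, §5].

(b) The bundle $\mathcal T=\bigoplus_{\chi\in\nabla}V_\chi\otimes\mathcal O_Y$ restricts to a tilting generator on $Y^{ss}/G$ with the same endomorphism algebra [14, Theorem 3.2].

(c) The factorizations whose underlying bundles are sums of twists of summands of $\mathcal T$ form a subcategory which restricts equivalently to $\operatorname{MF}(Y^{ss})$. See [14, Theorem 5.1 and its proof].

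The $\tilde H$-equivariant forms of these statements follow by descent. A graded factorization is the sum of a contractible one and of one whose differential vanishes at the origin. So (c) says that **restriction $\mathcal W\to D(Q)$ is an equivalence.**

**2.3.** For $v\in K^{\mathbb G}(Z)$, let $P(v)=j_*v\in K^{\mathbb G}(M)$. This is a virtual character of $\mathbb G$. For $x\in\mathbf W'$, let $P(x)$ be the value of $P$ on the lift of $x$ to $K(\mathcal W)$.

**Lemma.** *If all weights of $P(v)$ lie in $\nabla$, then $P(v)=P(v|_Q)$.*

*Proof.* Write $P(v)=\sum_{\chi\in\nabla}p_\chi V_\chi$ with $p_\chi\in\mathbf R$. It suffices to show that $p_\chi$ depends only on $v|_Q$.

By (b), the simple graded $\operatorname{End}(\mathcal T)$-modules give complexes $S_\chi$ on $Y^{ss}/G$, dual to the summands of $\mathcal T$. They are supported on the fibre over the vertex of $Y/\!\!/G$. Thus $p_\chi^*$ is the Euler pairing of $P(v)$ with $S_\chi$.

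The class of $S_\chi$ is a combination of classes of sheaves $S$ on the reduced fibre. There $\varphi=0$, so $S$ with the zero differential is a factorization. The Euler pairing of $P(v)$ with $S$ is then the Euler pairing of $v$ with $S$ in $\operatorname{MF}(Y^{ss})$. By (a), it depends only on $v|_Q$. ∎

## 3. Weights on the nilpotent cone

**3.1.** Grade $\mathcal O(\mathfrak g)$ so that linear forms have degree $2$. The shift $\langle1\rangle$ lowers degrees by one. Let $\mathcal N\subset\mathfrak g$ be the nilpotent cone. Let $\mathcal P$ be the category of graded $G$-equivariant perverse coherent sheaves on $\mathcal N$, for the perversity $\operatorname{codim}/2$. We recall the following facts from [1], [5], [6].

(a) The category $\mathcal P$ has finite length, and $D^b(\mathcal P)=D(\mathcal N)$. It is stable under $\mathcal Hom(-,\mathcal O_{\mathcal N})$ and under tensor products with $G$-modules.

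(b) Its simple objects are the $I_\chi\langle l\rangle$, with $\chi$ dominant and $l\in\mathbb Z$. Among them are $I_0=\mathcal O_{\mathcal N}$ and a shift of the skyscraper at $0$. A shift of $I_\chi$ occurs in $V_\chi\otimes\mathcal O_{\mathcal N}$.

(c) The direct image $A_\chi$ of $\mathcal O(\chi)$ by the Springer resolution lies in $\mathcal P$. Its composition factors are one shift of $I_\chi$, and shifts of objects $I_{\chi'}$ with $\chi'<\chi$.

**3.2.** Let $\operatorname{fib}(U)=U\otimes_{\mathcal O(\mathfrak g)}\mathbb C$ be the derived fibre at $0\in\mathfrak g$.

**Lemma.** *Only modules $V_{\chi'}$ with $\chi'\le\chi$ occur in $\operatorname{fib}(I_\chi)$. The multiplicity of $V_\chi$ has nonzero graded Euler characteristic.*

*Proof.* By 3.1(c) and induction, it suffices to treat $A_\chi$. The Koszul resolution shows that $\operatorname{fib}(A_\chi)$ is computed by $R\Gamma(G/B,\Lambda^\bullet\mathfrak b\otimes\mathcal O(\chi))$, where $\mathfrak b$ has the negative roots. If $\eta$ is a sum of distinct positive roots, then $\chi+\rho-\eta$ is a weight of $V_\chi\otimes V_\rho$. So Bott's theorem gives the first claim. The term $\Lambda^0$ is the only one in the lowest degree, and it contributes $V_\chi$. ∎

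Let $\mathbb D$ be $\mathcal Hom(-,\mathcal O_{\mathcal N})$, followed by the twist by $\xi\mapsto{}^t\xi$ and $g\mapsto{}^tg^{-1}$. Since $\mathcal N$ is a complete intersection, $\operatorname{fib}(\mathbb DU)$ is the twisted dual of $\operatorname{fib}(U)$, up to a fixed shift. By the lemma, $\mathbb DI_\chi$ is a shift of $I_\chi$. This shift is even, because $A_\chi$ lives in even degrees. We normalize $I_\chi$ so that $\mathbb DI_\chi=I_\chi$, and we define the *weight* by
$$\operatorname{wt}(I_\chi\langle l\rangle)=l.$$

**3.3.** For a $G$-module $E$, the action of $\mathfrak g$ gives a map $\xi:E\otimes U\langle-2\rangle\to E\otimes U$.

Let $\mathrm{Fl}$ be the affine flag variety of the Langlands dual group over $\overline{\mathbb F}_p$. Identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $\mathcal Z_E$ be the central sheaf [13], and let $\mathcal P^\circ$ be the ungraded version of $\mathcal P$. We use the following theorem of Arkhipov and Bezrukavnikov. See [3, Theorem 1, Proposition 1], [6, Theorems 1, 2 and §2.3], and [2] for reductive groups.

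*There is a Serre quotient functor $\Upsilon$ from Iwahori-equivariant perverse sheaves on $\mathrm{Fl}$ to $\mathcal P^\circ$, taking the unit to $\mathcal O_{\mathcal N}$. There are natural isomorphisms $\Upsilon(\mathcal Z_E\star K)\simeq E\otimes\Upsilon(K)$ taking the logarithm of the monodromy of $\mathcal Z_E$ to $\xi$. These data intertwine Frobenius with the dilation of $\mathcal N$ by $p$.*

An object of $\mathcal P$ is canonically isomorphic to its dilate. So its unique lift having no subobject or quotient killed by $\Upsilon$ is a Weil sheaf. In particular, each simple object $L\in\mathcal P$ has a Frobenius weight. The object $\mathcal O_{\mathcal N}$ has Frobenius weight $0$, and $\langle1\rangle$ raises this weight by one.

**Lemma.**

1. *The Frobenius weight of $L$ is $\operatorname{wt}(L)$.*
2. *If $L,L'$ are simple and $\operatorname{Ext}^1_{\mathcal P}(L,L')\ne0$, then $\operatorname{wt}(L')<\operatorname{wt}(L)$.*

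*Proof.* Consider the shifts of $I_\chi$ occurring in $V_\chi\otimes\mathcal O_{\mathcal N}$. Their weights are symmetric about $0$, because this object is fixed by $\mathbb D$. Their Frobenius weights are symmetric about $0$, because $\mathcal Z_{V_\chi}$ is Verdier self-dual. Taking averages gives Claim 1.

Mixed perverse sheaves have a weight filtration with geometrically semisimple layers [4, 5.3.5, 5.3.8]. So an extension with $\operatorname{wt}(L')\ge\operatorname{wt}(L)$ splits in $\mathcal P^\circ$, and hence in $\mathcal P$. ∎

**3.4.** Fix a simple object $L\in\mathcal P$, a $G$-module $E$, and $k\geq1$. Put $S=\{1,\dots,k\}$. Let $\xi_a$ be $\xi$ acting on the $a$-th factor of $E^{\otimes k}\otimes L$. For $J\subset S$, put $\xi_J=\prod_{a\in J}\xi_a$, and let $K_J\subset E^{\otimes k}\otimes L$ be its kernel.

**Proposition.** *The composition factors of $K_S\big/\sum_aK_{S\setminus a}$ have weight $<\operatorname{wt}(L)+k$.*

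*Proof.* Write $L=\Upsilon(K)$, with $K$ simple and pure of weight $w=\operatorname{wt}(L)$.

Let $\mathcal G$ be the group scheme over $\mathbb A^1$ obtained from the dual group by imposing an Iwahori structure at $0$. Its Grassmannian has fibre $\mathrm{Fl}$ at $0$. Over $\mathbb G_m$ it carries the Satake sheaf $\mathcal S$ of $E$, which we normalize to be perverse and pure of weight $1$. The sheaf $\mathcal Z_E$ is its nearby cycle sheaf, and the monodromy is unipotent.

Let $\widetilde{\mathrm{Gr}}\to\mathbb A^k$ classify chains of $k+1$ modifications of the trivial $\mathcal G$-bundle, at the points $t_1,\dots,t_k,0$. Let $\pi:\widetilde{\mathrm{Gr}}\to\mathrm{Gr}$ retain only the composite modification. Over $\mathbb G_m^k$, put
$$\mathcal F=\pi_*(\mathcal S\,\tilde\boxtimes\cdots\tilde\boxtimes\,\mathcal S\,\tilde\boxtimes\,K).$$
This is the external product of a fusion product with $K$. It is perverse and pure of weight $w+k$.

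Let $u$ be the affine open embedding of the part of $\mathrm{Gr}$ over $\mathbb G_m^k$. Let $i$ be the embedding of the fibre $\mathrm{Fl}$ over $0$. Put
$$\mathcal R=\ker(u_!\mathcal F\to u_*\mathcal F).$$
The sheaf $u_!\mathcal F$ has weights $\le w+k$. It has no quotient supported on the boundary, so its layer of weight $w+k$ is $u_{!*}\mathcal F$. Hence $\mathcal R$ has weights $<w+k$, and so does its quotient ${}^pH^0i^*\mathcal R$. We now compute this quotient.

For $J\subset S$, define $\Theta_J$ by applying, successively for $a=1,\dots,k$, unipotent vanishing cycles along $t_a$ if $a\in J$, and unipotent nearby cycles otherwise. These functors are exact. They come with maps $\operatorname{can}_a:\Theta_{J\setminus a}\to\Theta_J$. In one variable, ${}^pH^0i^*$ is the cokernel of $\operatorname{can}$. Iterating gives
$${}^pH^0i^*\mathcal R=\Theta_S\mathcal R\Big/\sum_a\operatorname{can}_a(\Theta_{S\setminus a}\mathcal R).\tag{3.4.1}$$

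In one variable, the vanishing cycles of the $!$-extension and of the $*$-extension of $\mathcal S$ are $\mathcal Z_E$ and $\mathcal Z_E(-1)$. The map between them is the logarithm of the monodromy. For the $!$-extension, $\operatorname{can}$ is the identity.

Now $\pi$ is proper on supports. Locally in the smooth topology, the twisted product is an external product, with $t_a$ pulled back from the $a$-th factor. By the Künneth formula and proper base change, the map $\Theta_Ju_!\mathcal F\to\Theta_Ju_*\mathcal F$ is therefore
$$\mathcal Z_E^{\star k}\star K\longrightarrow\mathcal Z_E^{\star k}\star K\,(-|J|),$$
given by the product of the logarithms of the monodromies indexed by $J$. The maps $\operatorname{can}_a$ are the identity on the source.

Thus $\Upsilon\Theta_J\mathcal R=K_J$, and the maps $\operatorname{can}_a$ become the inclusions. Apply $\Upsilon$ to (3.4.1) and use Lemma 3.3.1. ∎

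## 4. Clifford modules

**4.1.** Let $C$ be the graded $\mathcal O(\mathfrak g)$-algebra generated by $M$ in degree $1$, with relations
$$n^2=0,\qquad (n^*)^2=0,\qquad nn^*+n^*n=\langle n^*,\xi n\rangle\qquad(n\in N,\ n^*\in N^*).$$
As a module, $C=\Lambda M\otimes\mathcal O(\mathfrak g)$. Let $C_{\mathcal N}$ be its restriction to $\mathcal N$. Modules are graded and $G\times H$-equivariant. We now include $H$-equivariance in $\mathcal P$. Its simple objects become the $X\otimes I_\chi\langle l\rangle$ with $X\in\mathbf X$, and such an object has weight $l$.

The functor $C_{\mathcal N}\otimes-$ is $t$-exact on $D(\mathcal N)$. So $D(C_{\mathcal N})$ has a $t$-structure for which the forgetful functor is $t$-exact, see [11, §2.1]. Its heart $\mathcal P_C$ consists of the objects $U\in\mathcal P$ with a map $M\otimes U\langle-1\rangle\to U$ satisfying the relations above.

The cocharacter $\sigma$ decomposes $U$ into *levels*. The space $N$ raises the level by one, and $N^*$ lowers it by one. For a simple object $L\in\mathcal P$, let $N^*$ act by zero and form the induced module
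$$\Delta(L)=\bigoplus_k\Lambda^kN\otimes L\langle-k\rangle.$$
It has a unique maximal subobject $R=\bigoplus R_k$, the largest one not meeting $L$. Put $\mathbb L(L)=\Delta(L)/R$. Every simple object of $\mathcal P_C$ has this form, with $L$ its lowest level. We set $\operatorname{wt}\mathbb L(L)=\operatorname{wt}L$.

The subobject $R_k$ is the part of $\Lambda^kN\otimes L\langle-k\rangle$ killed by $\Lambda^kN^*$. The relations show that $n_1^*\cdots n_k^*\,n_k\cdots n_1$ acts on $L$ by $\det\langle n_a^*,\xi n_b\rangle$. Hence
$$R_k=\ker\big(\xi_1\cdots\xi_k\ \text{on}\ \Lambda^kN\otimes L\big)\langle-k\rangle.$$
Thus, with $E=N$ in 3.4, the quotient $R_k/NR_{k-1}$ is the antisymmetric part of $(K_S/\sum_aK_{S\setminus a})\langle-k\rangle$. Proposition 3.4 gives:
$$\text{the composition factors of }R_k/NR_{k-1}\text{ have weight }<\operatorname{wt}L.\tag{4.1.1}$$

The trace forms identify $N$ with $N^*$. They give an anti-involution of $C$ exchanging $N$ and $N^*$ and covering the transposition of $\mathfrak g$. Using it, and twisting $H$ as we twisted $G$, we extend $\mathbb D$ to $D(C_{\mathcal N})$ and $D(C)$. It preserves levels, so $\mathbb D\mathbb L(L)=\mathbb L(\mathbb DL)$. In particular it fixes the simple objects of weight $0$.

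**4.2. Proposition.** *Let $\mathbb L,\mathbb L'\in\mathcal P_C$ be simple of weight $0$. Then*
$$\operatorname{Hom}_{D(C)}(\mathbb L,\mathbb L'\langle l\rangle[k])=0\quad\text{unless}\quad 0\le k\le-l.$$
*For $k=0$, this space is $\mathbb C$ if $\mathbb L\simeq\mathbb L'\langle l\rangle$, and zero otherwise.*

*Proof.* We first show that a nonsplit extension
$$0\to\mathbb L(L')\to U\to\mathbb L(L)\to0$$
in $\mathcal P_C$ forces $\operatorname{wt}L'<\operatorname{wt}L$. Let $n,n'$ be the levels of $L,L'$. Applying $\mathbb D$ if needed, we may assume $n\le n'$.

Suppose $n=n'$. A splitting at level $n$ would give a map $\Delta(L)\to U$ whose image splits the extension. So the extension of $L$ by $L'$ is nonsplit, and Lemma 3.3.2 applies.

Suppose $n<n'$. Then $L$ is the lowest level of $U$. The map $\Delta(L)\to U$ is onto, since the extension is nonsplit. So $R$ maps onto $\mathbb L(L')$, and $L'$ is a quotient of $R_k/NR_{k-1}$ for $k=n'-n$. Apply (4.1.1).

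Next we show that $D^b(\mathcal P_C)=D(C_{\mathcal N})$. Let $x:U\to U'[k]$ be a morphism, with $U,U'\in\mathcal P_C$ and $k>0$. By 3.1(a), its underlying morphism is killed by an epimorphism $U_1\to U$ in $\mathcal P$. By adjunction, $x$ is killed by the epimorphism $C_{\mathcal N}\otimes U_1\to U$. The equivalence follows from [4, 3.1.16].

In a category of finite length where $\operatorname{Ext}^1$ between simple objects lowers the weight by at least one, $\operatorname{Ext}^k$ lowers it by at least $k$. This proves the proposition with $C_{\mathcal N}$ in place of $C$.

Finally, $\mathcal N$ is cut out by a regular sequence of invariants of degrees $\geq2$. So $C_{\mathcal N}\otimes_C\mathbb L$ is filtered by $\mathbb L$ and by objects $\mathbb L\langle-e\rangle[r]$ with $r\ge1$ and $e\geq2r$. Such an object contributes only if $0\le k-r\le-l-e$. This implies $1\le k\le-l$. ∎

**4.3.** Let $D_{\mathcal N}(C)\subset D(C)$ consist of the complexes supported set-theoretically on $\mathcal N$. It is generated by the simple objects of $\mathcal P_C$. By Proposition 4.2, these are the simple objects of the heart of a bounded $t$-structure on $D_{\mathcal N}(C)$. The case $N=0$ gives a $t$-structure on $D_{\mathcal N}(\mathfrak g)$, and the forgetful functor is $t$-exact. By the *factors* of a complex we mean the composition factors of its cohomology objects.

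**Lemma.** *If $U\in D_{\mathcal N}(C)$ and the weights of $\operatorname{fib}(U)$ lie in $\nabla$, then the same holds for all factors of $U$.*

*Proof.* The dominant weights in $\nabla$ form a lower set, since $\nabla$ is convex and Weyl group invariant. Forget the actions of $C$ and $H$. By Lemma 3.2, it suffices to show that $\chi\in\nabla$ when $\chi$ is maximal among the labels of the factors $I_\chi\langle l\rangle$ of $U$.

The functor $T=\operatorname{Hom}_G(V_\chi,\operatorname{fib}(-))$ kills the factors with other labels. It does not kill $I_\chi$. Let $a$ be the top degree of $T(I_\chi)$. Let $b$ be the top degree such that ${}^pH^bU$ contains a shift of $I_\chi$. Then
$$H^{a+b}T(U)=H^aT({}^pH^bU).$$
The functor $H^aT$ is right exact on subquotients of ${}^pH^bU$. Choose a quotient containing exactly one shift of $I_\chi$. Then $H^aT$ is nonzero on this quotient, hence on ${}^pH^bU$. So $V_\chi$ occurs in $\operatorname{fib}(U)$. ∎

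## 5. The involution and the metric

**5.1.** Every object of $D(C)$ is represented by a bounded complex $U$ of $C$-modules which are finite and free over $\mathcal O(\mathfrak g)$. Let $(c_a)$ and $(x_a)$ be dual bases of $M$ and $M^*$. Put
$$\mathsf K(U)=\Big(U\otimes\mathcal O(M),\ d_U+\sum_ac_a\otimes x_a\Big),$$
with the usual sign rule. The degree $m$ part of $U^i$ is placed in cohomological degree $i+m$, with character $q^m$. This is a factorization of $\varphi$, and
$$\mathsf K(U\langle-1\rangle)=q\,\mathsf K(U)[-1].$$

The functor $\mathsf K:D(C)\to\operatorname{MF}(Y)$ is an equivalence. This is a relative form of the Koszul duality of [8], and we recall the argument. The complex of morphisms from $\mathsf K(U)$ to $\mathsf K(U')$ is the Koszul complex computing $\operatorname{RHom}_C(U,U')$. So $\mathsf K$ is fully faithful.

For a factorization $\mathcal M$, the complex of $C$-modules $U=\operatorname{RHom}(\mathsf K(C),\mathcal M)$ is the restriction of $\mathcal M$ to $0\times\mathfrak g$. Thus it is bounded and coherent. The cone of $\mathsf K(U)\to\mathcal M$ is acyclic on $0\times\mathfrak g$, so it is contractible by the graded Nakayama lemma.

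We identify $D(C)$ with $D(Z)$ by $\mathsf K$ and 2.2(a). The skyscraper at $0$, with the zero action of $M$, corresponds to $\mathcal O_Z$ up to a shift and a power of $q$. We adjust the equivalence so that **$\mathcal O_Z$ is simple of weight $0$.** The fibre of $j_*\mathcal F$ at $0$ corresponds to $\operatorname{fib}(U)$, up to regrading.

Let $\mathcal F,\mathcal F'\in D(Z)$ be simple of weight $0$. Apply Proposition 4.2 to $\mathcal F$ and all $X\otimes\mathcal F'$ with $X\in\mathbf X$. We get
$$\operatorname{Ext}^{>0}_{Z/G}(\mathcal F,\mathcal F')=0.\tag{5.1.1}$$
We also get that only the powers $q^{-m}$ with $m\ge0$ occur in $\operatorname{Hom}_{Z/G}(\mathcal F,\mathcal F')$. The part with $m=0$ is given by Schur's lemma.

**5.2.** Let $B$ be the finite set of dominant weights $\chi$ such that $\mathbb L(I_\chi)$ lies in $\mathcal W$. For $b\in B$, let $\mathcal F_b\in\mathcal W$ be this object, and put $\mathcal E_b=\mathcal F_b|_Q$.

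**Proposition.**

1. *The objects $q^mX\otimes\mathcal F_b$ generate $\mathcal W$, and the classes $\mathcal E_b$ form an $\mathbf R$-basis of $\mathbf W'$.*
2. *The map $P$ is injective on $\mathbf W'$.*
3. *There is a unique involution $\beta'$ of $\mathbf W'$ such that*
$$P(\beta'x)=(-q^{-2})^{\dim G}\,\overline{P(x)}.$$
*It is bar-semilinear and fixes each $\mathcal E_b$.*

*Proof.* Let $U\in\mathcal W$, and let $c\in\mathcal O(\mathfrak g)^G$ have degree $e>0$. The action of $c^n$ on $U$ lies in $\operatorname{Ext}^{en}_Q(U|_Q,U|_Q)$, by 2.2. This group vanishes for large $n$, since $Q$ is smooth. Hence $\mathcal W\subset D_{\mathcal N}(C)$. Claim 1 now follows from Lemma 4.3.

The lowest level term of $P(\mathcal E_b)$ is the character of $\operatorname{fib}(I_b)$, up to a unit. Take the lowest level terms in an $\mathbf R$-linear relation among the $P(\mathcal E_b)$. They give a relation among these characters, which are independent by Lemma 3.2. This proves Claim 2.

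By 3.2, we have $P(\mathbb DU)=c\,\overline{P(U)}$ for a constant $c$. The object $\mathcal O_Z$ is self-dual, and $P(\mathcal O_Z)=\sum(-q^{-2})^k\Lambda^k\mathfrak g$. Hence $c=(-q^{-2})^{\dim G}$. Since $\mathbb D\mathcal F_b=\mathcal F_b$, Claim 3 follows. ∎

**5.3.** Let $\langle x,y\rangle=\sum(-1)^i\operatorname{Ext}^i_Q(x,y)$. It is a Laurent series in $q^{-1}$ whose coefficients are virtual $H$-modules. Put
$$\beta=q^{-d}\beta',\qquad (x|y)'=\langle\beta'x,y\rangle^\dagger,$$
$$(x\|y)=(\kappa_*x|y)',\qquad(x|y)=(\kappa_*x|\kappa_*y)'.$$
Applying $\mathbb D$ to the morphisms between the objects $X\otimes\mathcal F_b$ gives
$$(x|y)'=\big((y|x)'\big)^\dagger.\tag{5.3.1}$$

## 6. Construction of the signed basis

**6.1.** Let $\partial$ take $H$-invariants. Following Lusztig, put
$$\mathcal B'=\{x\in\mathbf W'\mid\beta'x=x,\ \partial(x|x)'\in1+q^{-1}\mathbb Z[[q^{-1}]]\},$$
$$\mathcal B=\{x\in\mathbf W\mid\beta\kappa_*x=\kappa_*x,\ \partial(x|x)\in1+q^{-1}\mathbb Z[q^{-1}]\}.$$
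Let $\mathbf R_+$ be the set of classes of $H$-modules.

**Theorem A.** *For every quiver variety and every slope, the following hold.*

1. *Each $\mathcal E_b$ is a vector bundle, and $\mathcal E=\bigoplus_b\mathcal E_b$ is a tilting generator on $Q$. The algebra $A=\operatorname{End}(\mathcal E)$, graded by the powers of $q^{-1}$, is Koszul with $A_0=\mathbb C^B$.*

2. *Let $\mathcal S_b$ be the complexes supported on $F$ which correspond to the simple graded $A$-modules. The map $\kappa_*$ is injective, $\beta$ preserves its image, and*
$$\mathcal B'=\{\pm X\mathcal E_b\},\qquad\mathcal B=\{\pm X\mathcal S_b\}\qquad(X\in\mathbf X,\ b\in B).$$
*These are signed bases of $\mathbf W'$ and $\mathbf W$ over $\mathbb Z[q,q^{-1}]$. They are dual for $\partial(\,\|\,)$.*

3. *The metrics are positive:*
$$(\mathcal E_b|\mathcal E_c)'\in\delta_{bc}+\sum_{m\ge1}q^{-m}\mathbf R_+,\qquad(\mathcal S_b|\mathcal S_c)\in\delta_{bc}+\sum_{m=1}^d(-q)^{-m}\mathbf R_+.$$

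*Proof.* We detect vector bundles by ample twists, as in [7]. Let $\mathcal L$ be a character of $G$ which induces the ample line bundle on $Y^{ss}/\!\!/G$. Let $\mathcal F,\mathcal F'$ be simple of weight $0$, not necessarily in $\mathcal W$. Then $\mathcal F'\otimes\mathcal L^n$ is also simple of weight $0$.

The morphisms from $\mathcal F$ to $\mathcal F'\otimes\mathcal L^n$ are computed in $\operatorname{MF}(Y)$ by the invariant sections of $E\otimes\mathcal L^n\otimes\mathcal O_Y$, for a fixed $\mathbb G$-module $E$. By Serre's theorem, restriction to $Y^{ss}$ does not change their derived invariant sections when $n$ is large and divisible. So (5.1.1) gives
$$\operatorname{Ext}_Q^{>0}(\mathcal F,\mathcal F'\otimes\mathcal L^n)=0$$
for such $n$. Hence $\mathcal Hom(\mathcal F,\mathcal F')|_Q$ has no cohomology sheaves in positive degrees.

Apply this to the pairs $(\mathcal O_Z,\mathcal F_b)$ and $(\mathcal F_b,\mathcal O_Z)$. Both $\mathcal E_b$ and its dual lie in degrees $\le0$. Therefore $\mathcal E_b$ is a vector bundle.

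By 2.2, 5.1 and Proposition 5.2.1, the bundle $\mathcal E$ is a generator without higher self-extensions. Moreover $A$ is nonnegatively graded, with $A_0=\mathbb C^B$. So $D(Q)\simeq D(A)$, and the $\mathcal S_b$ form an $\mathbf R$-basis of $\mathbf W$. We have $\langle\mathcal E_b,\mathcal S_c\rangle=\delta_{bc}$, so $\kappa_*$ is injective.

Koszulity follows from Kaledin's argument [7, §5.5]. Since $A$ is positively graded, only the powers $q^m$ with $m\ge i$ occur in $\operatorname{Ext}^i(\mathcal S_b,\mathcal S_c)$. Serre duality gives
$$\operatorname{Ext}^i(\mathcal S_b,\mathcal S_c)=q^d\operatorname{Ext}^{d-i}(\mathcal S_c,\mathcal S_b)^*.$$
So only $q^i$ occurs. This proves Claim 1.

By (5.3.1), we have $(\mathcal S_b\|\mathcal E_c)=\langle\mathcal E_c,\mathcal S_b\rangle=\delta_{bc}$. That is, $\langle\beta'\mathcal S_b,\mathcal E_c\rangle=\delta_{bc}$. Serre duality gives $\langle q^d\mathcal S_b,\mathcal E_c\rangle=\delta_{bc}$ as well. The Gram matrix of the $\mathcal E_b$ is the identity modulo $q^{-1}$, so the form is nondegenerate. Hence $\beta\mathcal S_b=\mathcal S_b$.

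Using Serre duality once more, we obtain
$$(\mathcal E_b|\mathcal E_c)'=\operatorname{Hom}(\mathcal E_b,\mathcal E_c)^\dagger,\qquad(\mathcal S_b|\mathcal S_c)=\sum_i(-1)^i\,\overline{\operatorname{Ext}^i(\mathcal S_c,\mathcal S_b)}.$$
Claim 3 now follows from Claim 1.

Thus $\{X\mathcal E_b\}$ and $\{X\mathcal S_b\}$ are dual bases, invariant under the involutions and orthonormal modulo $q^{-1}$. Expand an element of $\mathcal B'$ or $\mathcal B$ in the corresponding basis, as in [25, Proposition 7.1]. The leading term of its norm shows that the coefficients lie in $\mathbb Z[q^{-1}]$, with exactly one nonzero constant term, equal to $\pm1$. Invariance forces the coefficients to be constant. This proves Claim 2. ∎

**Remarks.** (1) The algebra $A$ depends on the slope but not on the stability condition.

(2) For any closed reductive subgroup of $H$, the classes $\mathcal E_b$ and $\mathcal S_b$ are again bases over the representation ring. So Theorem A holds for this subgroup, with the involutions obtained by base change.

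## 7. The Dynkin case

**7.1.** Assume that the quiver is of type $ADE$, and that $H$ is $G_\lambda$ or $T_\lambda$. We use the stability condition of [25]: no nonzero subrepresentation is contained in $V$. The vector $\alpha$ now varies. Put $|\alpha|=\sum a_i$, and write $j\sim i$ for adjacent vertices. Choose the slope
$$s_i=\tfrac12\Big(\ell_i+\sum_{j\sim i}a_j\Big)+\epsilon,\qquad0<\epsilon\ll1.$$

**Theorem B.** *Put $m=\frac12(\dim G-|\alpha|)-\dim N$. The involutions of [25] are $q^{2m}\beta$ and $q^{2m}\beta'$. Multiplication by $q^m$ takes our metrics and signed bases to those of [25].*

Let $\mathbf e_i,\mathbf f_i,\mathbf k_i$, $i\in I\cup\{0\}$, be the Kac–Moody generators of the quantum loop algebra. Let $\mathbf x^-_{in}$ be the lowering Drinfeld generators. Write $\beta_\lambda$ and $(\,|\,)_\lambda$ for the involution and the metric of [25] on $\bigoplus_\alpha\mathbf W$. We use the following facts from [25, §§5.3, 5.5, 6.1, 6.3].

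(a) This module is generated by its component $\mathbf R1_\lambda$ with $\alpha=0$. The map $\beta_\lambda$ is bar-semilinear, fixes $1_\lambda$, and commutes with all $\mathbf e_i,\mathbf f_i$. Moreover $\beta'_\lambda\kappa_*=q^d\kappa_*\beta_\lambda$.

(b) We have $(x|y)_\lambda=q^{-d}\langle\beta_\lambda x,y\rangle^\dagger$, see the proof of [25, Proposition 6.3]. This pairing is nondegenerate and satisfies (5.3.1). The adjoints of $\mathbf e_i$ and $\mathbf f_i$ are $q\mathbf k_i\mathbf f_i$ and $q\mathbf k_i^{-1}\mathbf e_i$.

**7.2.** We use shuffle algebras, with wheel conditions and degree bounds as in [22]. Scalars are extended to $\mathbb Q(q^{1/2})$.

Let $x_{ia}$ and $w_{ib}$ be the Chern roots of $V_i$ and $W_i$. Let $\Pi_\alpha$ be the product of the $x-y$ over the weights $x/y$ of $N$. For two variables, put
$$\omega(x,y)=\frac{q^{-c/2}x-q^{c/2}y}{x-y}.$$
Here $c$ is the Cartan integer $a_{ij}$ for a pair $x_{ia},x_{jb}$, and $c=-\delta_{ij}$ for a pair $x_{ia},w_{jb}$.

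The product $r*r'$ is the sum over shuffles of $rr'\prod\omega(x,y)$, where $x$ runs over the variables of $r$ and $y$ over those of $r'$. At most one factor is *framed*, that is, carries the variables $w$. Since $\overline{\omega(x,y)}=\omega(y,x)$, the bar reverses products. We write $z_i^n$ for the unframed function $x_{i1}^n$ of one variable.

For $v\in K^{\mathbb G}(Z)$, put
$$r(v)=\pm q^{3\dim N/2}\det(W)^{t_\alpha}\,P(v)/\Pi_\alpha.$$
The integer $t_\alpha$ is as in [25, 5.4]. The sign depends only on $\alpha$, and is chosen to absorb the orientation signs there. Define $r(x)$ for $x\in\mathbf W'$ in the same way. Let $\mathbf c$ be the Coxeter number.

**Lemma.**

1. *For each $v,i,n$ there are classes $v_1,v_2$ in dimension $\alpha+\alpha_i$ such that*
$$r(v_1)=z_i^n*r(v),\qquad v_1|_Q=q^{\mathbf cn}\mathbf x^-_{in}(v|_Q),$$
$$r(v_2)=r(v)*z_i^n,\qquad v_2|_Q=0.$$

2. *The numerator of $r(v)$ satisfies the wheel conditions: it vanishes when $(x_{i1},x_{i2})=(qx_{j1},q^{-1}x_{j1})$ with $j\sim i$.*

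*Proof.* Pull $v$ back to the stack of extensions of the simple module at $i$, of character $z$, by a framed representation. Then push it forward. By the Koszul resolution and Weyl's formula, $P(v)$ is multiplied by
$$\prod_x\frac{1-q^{-2}z/x}{1-x/z}\ \prod_y(1-q^{-1}y/z)$$
and symmetrized. Here $x$ runs over the old variables $x_{ia}$, and $y$ runs over the $w_{ib}$ and the $x_{jb}$ with $j\sim i$. Over the stable locus, this stack is the Hecke correspondence, see [26].

In [25, 5.4], the operator $\mathbf x^-_{in}$ is defined by the line bundle
$$q^{-\mathbf cn}z^n\prod_x(qx/z)\prod_y(z/q)$$
on this correspondence, up to a sign and a power of $\det W$. Including this twist, the factors become $-\omega(z,x)$ and $q^{-3/2}(z-y)\omega(z,y)$. This gives $v_1$.

The opposite extensions give $v_2$ in the same way. They contain the simple module as a subrepresentation, so they are unstable.

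For Claim 2, take the point of $M$ whose only nonzero entries form the path $x_{i1}\to x_{j1}\to x_{i2}$. Its moment map is nonzero, so $j_*v$ vanishes there. Its stabilizer contains the subtorus in the statement. ∎

**7.3.** Let $S$ be a nonempty set of variables $x_{ia}$, and scale them by $t$. Let $\deg_S$ be the degree at $t=\infty$, and $\operatorname{ord}_S$ the order at $t=0$. The polytope $\nabla$ is the Newton polytope of $\Pi_\alpha$ translated by $(\epsilon,\dots,\epsilon)$. So the weights of $P(v)$ lie in $\nabla$ if and only if $r=r(v)$ satisfies
$$\deg_Sr\le0,\qquad\operatorname{ord}_Sr\ge1\qquad\text{for all }S\ne\emptyset.\tag{7.3.1}$$

Let $r$ have weight $\nu$, meaning $\lambda-\alpha$ if $r$ is framed and $-\alpha$ otherwise. Let $u$ be unframed of dimension $\gamma$. When the variables of $u$ tend to $\infty$, the product of the $\omega$'s tends to $q^{(\gamma,\nu)/2}$ in $u*r$, and to $q^{-(\gamma,\nu)/2}$ in $r*u$. At $0$ these limits are exchanged. Put
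$$\mathsf F_ir=z_i^0*r-q^{-(\alpha_i,\nu)}\,r*z_i^0.$$
The leading terms cancel when the new variable tends to $0$. Hence $\mathsf F_i$ preserves each of the two conditions in (7.3.1). Like all shuffle products, it preserves the wheel conditions. We also have
$$\overline{\mathsf F_ir}=-q^{(\alpha_i,\nu)}\mathsf F_i\bar r.\tag{7.3.2}$$

Let $\mathcal K_\gamma$ be the space of unframed functions $P/\Pi_\gamma$, with $P$ a symmetric Laurent polynomial, which are homogeneous of degree $1$, satisfy the wheel conditions, and have $\operatorname{ord}_S\ge1$ for all $S\neq\emptyset$. Given homogeneity, the last condition says that $\deg_S\le0$ for all proper subsets $S$.

**Lemma.** *If $\mathcal K_\gamma\ne0$, then $\gamma$ is a root.*

*Proof.* Consider functions $P(x_1,\dots,x_k)/\prod_{a\le k,\,b\le n}(x_a-y_b)$ with $P$ a symmetric polynomial. Let $\mathcal V_{n,k}$ consist of those which vanish at $x_a=0$, are finite at $x_a=\infty$, and vanish at $(x_1,x_2)=(qy_b,q^{-1}y_b)$ for all $b$.

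We claim that $\mathcal V_{n,k}=0$ if $k>n$. This is clear for $n=0$. Otherwise, set $x_k=qy_b$ in $P$. The result is $\prod_{a<k}(x_a-q^{-1}y_b)$ times the numerator of an element of $\mathcal V_{n-1,k-1}$. It vanishes by induction. Since $P/x_k$ has degree $<n$ in $x_k$, we get $P=0$.

Give $\mathcal V_{n,k}$ the weight $\nu=n-2k$. The operator $\mathsf F$ acts on $\bigoplus_k\mathcal V_{n,k}$, with the $y_b$ as framing variables. Let $\mathsf e$ be the limit $x_k\to\infty$. The limits of $\omega$ give
$$\mathsf{eF}=q\,\mathsf{Fe}+q^{-\nu/2}(q^\nu-q^{-\nu}).$$
After rescaling $\mathsf e$ by $q^{\nu/2+1}/(q-q^{-1})$, this is a finite-dimensional $U_q(\mathfrak{sl}_2)$-module. So $\mathsf e^{2k-n}$ is injective on $\mathcal V_{n,k}$ when $2k>n$.

Now assume that $\gamma$ is not a simple root. Choose $i$ with $(\gamma,\alpha_i)>0$, and put $k=\gamma_i$, $n=\sum_{j\sim i}\gamma_j$. As a function of the $x_{ia}$, an element of $\mathcal K_\gamma$ lies in $\mathcal V_{n,k}$. Hence $k\le n<2k$, and $\mathsf e^{2k-n}$ embeds $\mathcal K_\gamma$ into $\mathcal K_{s_i\gamma}$, where $s_i$ denotes the simple reflection. The lemma follows by induction on $|\gamma|$. ∎

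**7.4.** *Proof of Theorem B.* Put $\tilde\beta=q^{2m}\beta$. Proposition 5.2.3 reads
$$r(\tilde\beta x)=c_\alpha\,\overline{r(x)},\qquad c_\alpha=(-q)^{-|\alpha|}q^{-d/2}.$$
With $\nu=\lambda-\alpha$, we have
$$c_{\alpha+\gamma}/c_\alpha=(-q)^{-|\gamma|}q^{(\gamma,\gamma)/2-(\gamma,\nu)}.\tag{7.4.1}$$
For $i\in I$, Lemmas 2.3 and 7.2 give $r(\mathbf f_ix)=\mathsf F_ir(x)$. By (7.3.2) and (7.4.1), the map $\tilde\beta$ commutes with $\mathbf f_i$.

Let $\theta$ be the highest root. By Drinfeld's formula, see [17], $\mathbf e_0$ is a nonzero multiple of $\mathbf u\mathbf k_\theta^{-1}$. Here $\mathbf u$ is an iterated $q$-commutator of one $\mathbf x^-_{j1}$ with elements $\mathbf f_i$, whose shuffle image, suitably normalized, is
$$u=\mathsf F_{i_p}\cdots\mathsf F_{i_1}(z_j^1).$$
Thus $u\in\mathcal K_\theta$, and $\bar u$ is a multiple of $u$. For $r=r(x)$, put
$$r'=u*r-q^{(\theta,\nu)}\,r*u.$$

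We claim that $r'$ satisfies (7.3.1). The condition on orders is clear. Each shuffle term has $\deg_S\le1$, with equality only if $S$ contains all the variables of $u$. If $S$ has dimension $\theta$, the leading terms cancel.

Suppose that $\deg_Sr'=1$, with $S$ minimal. Then $S$ has dimension $\gamma>\theta$. The leading coefficient, viewed as a function of the variables in $S$, has degree $1$ and satisfies the wheel conditions. By minimality, it has degree $\le0$ on proper subsets of $S$. So $\mathcal K_\gamma\ne0$, contradicting Lemma 7.3. This proves the claim.

Therefore $r'=r(\mathbf ux)$, by Lemmas 2.3 and 7.2. By (7.4.1), the map $\tilde\beta\mathbf u$ is a constant multiple of $q^{-2(\theta,\nu)}\mathbf u\tilde\beta$. Since $\mathbf k_\theta$ acts by $q^{(\theta,\nu)}$, the map $\tilde\beta$ commutes with $\mathbf e_0$ up to a constant independent of $\alpha$.

Put $\phi=\beta_\lambda\tilde\beta$. It is $\mathbf R$-linear, it commutes with $\mathbf f_i$ for $i\in I$, and $\phi\mathbf e_0=c\,\mathbf e_0\phi$ for a constant $c$. By 7.1(b), the pairing $(\phi x|y)_\lambda$ equals $q^{-2m}(x|y)$. So $\phi$ is self-adjoint, by (5.3.1).

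Taking adjoints shows that $\phi$ commutes with $\mathbf e_i$ for $i\in I$, and that $\phi\mathbf f_0=c^{-1}\mathbf f_0\phi$. Hence $\phi$ commutes with elements of loop degree $n$ up to the factor $c^n$. On $\mathbf R1_\lambda$, the map $\phi$ is the identity. If $\ell_i\ne0$, the Cartan element $\mathbf h_{i1}$ has loop degree $1$ and acts nontrivially there. So $c=1$, the case $\lambda=0$ being trivial. By 7.1(a), we get $\phi=1$.

Thus $\beta_\lambda=q^{2m}\beta$. The map $\kappa_*$ is an isomorphism over the fraction field of $\mathbf R$, so $\beta'_\lambda=q^{2m}\beta'$ as well. The statements about metrics and bases follow from 7.1(b). ∎

## 8. Example

Take one vertex, no arrow, $\ell=2$, and the slope of 7.1.

If $a=1$, then $Q=T^*\mathbb P^1$ and $\mathcal N=0$. The simple Clifford modules are characters, and $\nabla=[\epsilon,2+\epsilon]$. So $\mathcal E=\mathcal V\oplus\mathcal V^{\otimes2}$, where $\mathcal V$ is the tautological line bundle. Here $m=-2$.

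If $a=2$, then $Q$ is a point. The set $B$ has one element, given by $\mathbb L(\det V\otimes\mathcal O_{\mathcal N})$. This module has three levels, and
$$P=q^{-2}(1-q^{-2})^2x_1x_2\left((q+q^{-1})\Big(1+\frac{x_1x_2}{w_1w_2}\Big)-(x_1+x_2)(w_1^{-1}+w_2^{-1})\right).$$
Set $x_a=qw_a$ and divide by $P(\mathcal O_Z)$. We get $\mathcal E=q^3\det W$. Here $m=-3$.

In both cases $q^m\mathcal E$ gives the basis computed in [25, §8].
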